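# Spheres of codimension two with no PL approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for each $n\ge5$ there is a topological embedding $S^{n-2}\to S^n$, locally flat except at one point, that can be approximated neither by PL embeddings (even locally knotted ones) nor by locally flat embeddings. Earlier counterexamples to PL approximation in codimension two depend on the fundamental group of the embedded manifold or on gauge theory in dimension four. The same wild point can be inserted into any closed orientable PL submanifold $M^{n-2}\subset S^n$. Consequently, the limits of PL embeddings are nowhere dense among the topological embeddings $M\to S^n$.

The example is an infinite tower of the kind used by Melikhov and Repovš to compare wild links with PL links. The obstruction is the product of a $2$-adic and a $3$-adic cohomology class. In the complement of a polyhedron both classes are rational, and their product vanishes for a $5$-adic reason.

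## 1. Introduction

The obstruction is described in §2, which also reduces the main theorems to the existence of one model sphere. That sphere is constructed in §3, without using the results of §2. The present section states the results and explains where they come from. Manifolds denoted by $M$ and $W$ have no boundary, and PL embeddings are not assumed to be locally flat. Homology is integral unless coefficients are shown.

### 1.1. Definition

Let $M$ be a closed connected PL $(n-2)$-manifold and $W$ a PL $n$-manifold. A topological embedding $f\colon M\to W$ will be called *stably wild* if $f(M)$ has an open neighborhood $U$ within which $f$ is homotopic neither to a PL embedding nor to a locally flat topological embedding. Maps sufficiently close to $f$ are homotopic to it in $U$. So a stably wild embedding cannot be approximated by embeddings of either kind.

A PL embedding $f_0\colon M\to W$ with regular neighborhood $N$ will be called *homologically framed* if some homomorphism $H_1(N\setminus f_0(M))\to\mathbb Z$ sends a meridian to $1$. The zero section of $M\times\mathbb R^2$ is an example. So is every PL embedding of an orientable $M$ in $S^n$, where the linking number gives the homomorphism.

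### 1.2. The approximation problem

Can a topological embedding of one PL manifold in another be approximated by PL embeddings? In codimension at least three it can, by the theorems of Chernavskii [Ch] and Miller [Mil]. In codimension one there are Bing's approximation theorem for surfaces [Bi] and the locally flat approximation theorem of Ancel and Cannon [AC]. The following is known in codimension two (see [DV; Chapter 6] for background).

(i) Knots in $3$-manifolds can be approximated, by general position. Venema proved that disks in $4$-manifolds can be approximated as well [Ve].

(ii) Matsumoto found a compact $4$-manifold, homotopy equivalent to the torus, with no PL spine [Ma1]. Giffen's shift-spinning construction provides it with a wild spine, which therefore has no PL approximation. This was observed by Giffen and by Eaton, Pixley and Venema, and was carried to higher dimensions in [Ma2]. These examples use the fundamental group of $M$. For simply connected $M$ of high dimension, PL spines exist by a theorem of Cappell and Shaneson [CS].

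(iii) Hayden and Piccirillo found locally flat $2$-spheres in $S^4$ with no PL approximation [HP]. Their obstruction comes from gauge theory and is special to dimension four.

As far as we know, the problem has remained open for $S^{n-2}\to S^n$ in every dimension $n\ge5$, and no counterexample with simply connected $M$ has been available in these dimensions.

**Theorem 1.1.** *For each $n\ge5$ there exists a stably wild embedding $S^{n-2}\to S^n$ that is locally flat except at one point.*

Together with (i) and (iii), this shows that PL approximation of embeddings $S^{n-2}\to S^n$, $n\ge3$, is always possible only when $n=3$. Theorem 1.1 is obtained by applying the next result to the unknot.

**Theorem 1.2.** *Let $n\ge5$, and let $f_0\colon M^{n-2}\to W^n$ be a homologically framed PL embedding. Then $f_0$ can be modified within an arbitrarily small ball $B\subset W$ so that it becomes stably wild, and is locally flat in $B$ except at one point.*

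In particular, every closed connected PL manifold $M$ of dimension at least three has a stably wild embedding in $M\times\mathbb R^2$.

**Corollary 1.3.** *Let $n\ge5$ and let $M$ be orientable. In the space of topological embeddings $M^{n-2}\to S^n$ with the uniform topology, the closure of the set of PL embeddings is nowhere dense.*

*Proof.* An open set that meets this closure contains a PL embedding. By Theorem 1.2 it also contains a stably wild embedding, which lies outside the closure. ∎

### 1.3. Towers and completions

We start from an idea of Melikhov and Repovš [MR]. They compare wild links with PL links by means of chains of polyhedra, each null-homotopic in the next. A chain of length $k$ hides a crossing change from the first $k$ of Cochran's invariants. Consequently the power series $\sum\beta^kz^k$ extends to wild links [MR; Corollaries 3.6, 3.7]. For PL links this series is the expansion at $t=1$ of a rational function of $t$, due to Kojima and Yamasaki [KY], whose definition fails for a version of Milnor's wild link [Mi]. Thus an infinite tower respects what survives completion at $t=1$, but need not respect what depends on finiteness.

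In dimension three this does not obstruct approximation. We turn it into an obstruction as follows. An integral power series in $t-1$ can be evaluated at any integer $\lambda\equiv1\pmod p$, and the value is a $p$-adic integer. For a polyhedron such values are rational, so those belonging to different primes can interact. We use
$$-1\equiv1\pmod2,\qquad 4\equiv1\pmod3,\qquad(-1)\cdot4\equiv1\pmod5$$
to show that two particular loops cannot commute in the complement of a PL embedding. We then make them commute in the complement of a wild one. The price is a homology class of order $5$, which each stage of a tower passes on to the next.

The other ingredients are classical. Lemma 2.1 is a form of the argument behind the use of prime powers in knot concordance (compare [CG], [Le2]). The tower is realized by an infinite version of Kervaire's construction of knots with a given group [Ke].

## 2. Products at different primes

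### 2.1. Preliminaries

Let $Z$ be a connected CW complex with a homomorphism $\varphi\colon\pi_1(Z)\to\mathbb Z$. If $\lambda$ is a unit of a commutative ring $R$, we write $R_\lambda$ for the local system $R$ on which $g$ acts as multiplication by $\lambda^{\varphi(g)}$. The $p$-adic integers are denoted by $\mathbb Z_p$.

**Lemma 2.1.** *Let $K\subset Z$ be a subcomplex with $H_i(Z,K)=0$ for $i\le2$. Let $\lambda$ be an integer and $p$ a prime dividing $\lambda-1$.*

*(a) $H^i(Z,K;(\mathbb Z_p)_\lambda)=0$ for $i\le2$.*

*(b) If $Z$ is finite, then $H^i(Z,K;\mathbb Q_\lambda)=0$ for $i\le2$.*

*Proof. (a)* Modulo $p$ the cellular cochain complex becomes the untwisted complex with coefficients in $\mathbb Z/p$, which is exact in degrees $\le2$. So a cocycle $x$ in such a degree can be written as $\delta y_0+px_1$. The cochain groups are torsion free, so $x_1$ is again a cocycle. Repeating, we get $x=\delta(\sum p^jy_j)$, where the series converges on each cell.

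*(b)* Since $Z$ is finite, the cochain complex with coefficients in $(\mathbb Q_p)_\lambda$ is the complex of (a) tensored with $\mathbb Q$. It is also obtained from the complex with coefficients in $\mathbb Q_\lambda$ by extending the field of scalars. ∎

### 2.2. A finiteness result

Consider the relations
$$tat^{-1}=a^{-1},\qquad tbt^{-1}=b^4.\tag{$*$}$$

**Theorem 2.2.** *Let $A\subset Z$ be finite connected CW complexes with $H_1(Z,A)\cong\mathbb Z/6$ and $H_2(Z,A)=0$. Let $t\in\pi_1(A)$, and suppose that $\varphi(t)=1$ for some homomorphism $\varphi\colon\pi_1(A)\to\mathbb Z$. If $a,b\in\pi_1(Z)$ satisfy $(*)$ and their classes generate $H_1(Z,A)$, then $ab\ne ba$.*

*Proof.* Form $K$ from $A$ by adding two loops $a,b$ and two $2$-cells for the relations $(*)$. The inclusion of $A$ extends to a cellular map $K\to Z$. Replacing $Z$ by the mapping cylinder, we may assume that $A\subset K\subset Z$.

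The group $H_1(K,A)=\mathbb Z/2\oplus\mathbb Z/3$ maps onto $H_1(Z,A)$, hence isomorphically. The exact sequence of the triple gives $H_i(Z,K)=0$ for $i\le2$. Extend $\varphi$ to $\pi_1(K)$ by $\varphi(a)=\varphi(b)=0$, and then to $\pi_1(Z)$ using $H_1(K)\cong H_1(Z)$. Lemma 2.1(b), with $p=2,3,5$, yields
$$H^2(Z,K;\mathbb Q_\lambda)=0\qquad\text{for }\lambda=-1,\ 4,\ -4.\tag{1}$$

The cochain complex of $(K,A)$ with coefficients in $\mathbb Q_\lambda$ is concentrated in degrees $1$ and $2$. In suitable bases its differential is
$$(x,y)\mapsto\big((\lambda+1)x,\ (\lambda-4)y\big),$$
where $x$ and $y$ are the values of the cochain on $a$ and $b$. So $(1,0)$ is a cocycle for $\lambda=-1$, and $(0,1)$ is a cocycle for $\lambda=4$. By (1) their classes extend to
$$\alpha\in H^1(Z,A;\mathbb Q_{-1}),\qquad\beta\in H^1(Z,A;\mathbb Q_4).$$
For $\lambda=-4$ the differential is invertible, so $H^2(K,A;\mathbb Q_{-4})=0$. By (1) again, $H^2(Z,A;\mathbb Q_{-4})=0$. Since $\mathbb Q_{-1}\otimes\mathbb Q_4=\mathbb Q_{-4}$, it follows that $\alpha\smile\beta=0$.

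If $a$ and $b$ commute, they define a map $S^1\times S^1\to Z$. The three local systems pull back to trivial ones, because $\varphi(a)=\varphi(b)=0$. The images of $\alpha$ and $\beta$ in absolute cohomology pull back to the basis of $H^1(S^1\times S^1;\mathbb Q)$ dual to $a,b$. The product of these basis elements is nonzero, a contradiction. ∎

*Remark.* Nilpotent quotients cannot detect this commutator. The relations $(*)$ put $a^{2^k}$ and $b^{3^k}$ in the $(k+1)$st term of the lower central series, and elements of coprime finite orders commute in a nilpotent group.

### 2.3. Stable wildness

The geometric input is the following theorem, proved in §3.

**Theorem 2.3.** *For each $n\ge5$ there exist a closed connected orientable topological $n$-manifold $P$, an $(n-2)$-sphere $\Sigma\subset P$, a point $\infty\in\Sigma$, and an open neighborhood $O$ of $\Sigma$ identified with an open subset of $S^n$, such that:*

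*(a) $\Sigma\setminus\infty$ is a locally flat PL copy of $\mathbb R^{n-2}$ in $S^n\setminus\infty$;*

*(b) $H_1(P)\cong\mathbb Z/6$ and $H_2(P)=0$;*

*(c) $\pi_1(P\setminus\Sigma)$ contains a meridian $t$ of $\Sigma\setminus\infty$ and commuting elements $a,b$ that satisfy $(*)$ and whose classes generate $H_1(P)$.*

*Proof of Theorem 1.2.* Let $N$ be a regular neighborhood of $f_0(M)$, and put $A=\partial N$. Then $A$ is connected and is a deformation retract of $N\setminus f_0(M)$. Near an interior point of a top-dimensional simplex of $f_0(M)$, choose a small PL ball $B\subset\operatorname{Int}N$ that forms an unknotted ball pair with $B\cap f_0(M)$.

Represent $t,a,b$ by loops in $P\setminus\Sigma$, and their three relations by singular disks. Choose a small unknotted ball pair $(B',B'\cap\Sigma)$ in $O\setminus\infty$ that misses these loops and disks. Then $\Sigma\setminus\operatorname{Int}B'$ is a topological $(n-2)$-cell in the PL ball $S^n\setminus\operatorname{Int}B'$. Substitute this pair for $(B,B\cap f_0(M))$ along a PL homeomorphism of the boundary pairs. This gives an embedding $f\colon M\to N$ that differs from $f_0$ only within $B$, where it is locally flat except possibly at one point.

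Substituting $P\setminus\operatorname{Int}B'$ for $B$ instead, we obtain a connected sum $N'=N\#P$. The set
$$U_1=(\operatorname{Int}N\setminus B)\cup(O\setminus\operatorname{Int}B')$$
is an open neighborhood of $f(M)$ in both $N$ and $N'$. We now work in $N'$.

The meridian $t$ is freely homotopic in $N'\setminus f(M)$ to a meridian on $\partial B$, and hence to a loop in $A$. After conjugating $t,a,b$ simultaneously, we may assume that $t$ comes from $\pi_1(A)$. Since $f_0$ is homologically framed, $\varphi(t)=1$ for some $\varphi\colon\pi_1(A)\to\mathbb Z$. Choose a compact set $C\subset N'\setminus f(M)$ containing the three based loops and singular disks for their three relations. Put $U=U_1\setminus C$.

Suppose that $g\colon M\to U$ is a PL or locally flat embedding homotopic to $f$ in $U$. In the first case $g(M)$ has a regular neighborhood in $U$. In the second it has a normal disk bundle, as does every locally flat submanifold of codimension two when $n\ge5$ [KS]. Let $Z$ be the complement in $N'$ of the interior of this neighborhood. It is a compact connected manifold and a deformation retract of $N'\setminus g(M)$. Compact ANRs have finite homotopy type [We], so $(Z,A)$ is homotopy equivalent to a finite CW pair. Since $C\subset Z$, the elements $a,b\in\pi_1(Z)$ commute and satisfy $(*)$.

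It remains to compute $H_i(Z,A)$ for $i=1,2$. In this paragraph cohomology has coefficients in the orientation system of $N$, $N'$ or $P$, or in its pullback to $M$. Let $\kappa\colon N'\to N$ be the identity outside $P\setminus\operatorname{Int}B'$ and map that set into $B$. Then $\kappa g\simeq\kappa f\simeq f_0$, which is a homotopy equivalence $M\to N$. So $g^*\kappa^*$ is an isomorphism, and we have split exact sequences
$$0\to H^j(N',g(M))\to H^j(N')\xrightarrow{g^*}H^j(M)\to0.$$
For $0<j<n$ we have $H^j(N')=\kappa^*H^j(N)\oplus H^j(P)$, so the left-hand group is isomorphic to $H^j(P)$. By duality, for $i=1,2$ the map $H_i(Z,A)\to H_i(N',A)$ is injective, and
$$H_i(Z,A)\cong H^{n-i}(P)\cong H_i(P).$$

Thus $H_2(Z,A)=0$ and $H_1(Z,A)\cong\mathbb Z/6$. The classes of $a$ and $b$ generate the summand $H_1(P)$ of $H_1(N',A)$, which has order $6$. Hence they generate $H_1(Z,A)$. This contradicts Theorem 2.2, so $f$ is stably wild. ∎

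## 3. The tower

### 3.1. The group

Let $G$ have generators $t$ and $a_i,b_i$ ($i\ge0$), and relators
$$r_i=ta_it^{-1}a_i,\qquad s_i=b_i^4tb_i^{-1}t^{-1},\qquad c_i=[a_i,b_i]\qquad(i\ge0),$$
$$u_i=a_i^5a_{i-1}^{-2},\qquad v_i=b_ib_{i-1}^{-3}\qquad(i\ge1).$$
Let $L$ be the $2$-complex of this presentation. Its cells will be denoted by the same letters. For a set $I$ of consecutive indices, let $L_I$ consist of $t$, the $a_i$ and $b_i$ with $i\in I$, and all $2$-cells whose relators involve only these generators.

The cellular boundaries are
$$\partial r_i=2a_i,\quad\partial s_i=3b_i,\quad\partial c_i=0,\quad\partial u_i=5a_i-2a_{i-1},\quad\partial v_i=b_i-3b_{i-1}.$$
For $i\ge1$ define $2$-chains
$$u_i'=u_i-2r_i+r_{i-1},\qquad\rho_i=r_i-2u_i'=5r_i-2u_i-2r_{i-1},$$
$$v_i'=v_i+s_{i-1},\qquad\sigma_i=s_i-3v_i'=s_i-3v_i-3s_{i-1}.$$
Then $\partial u_i'=a_i$, $\partial v_i'=b_i$ and $\partial\rho_i=\partial\sigma_i=0$.

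**Lemma 3.1.** *(a) The chains $r_0,s_0$, the $c_i$ ($i\ge0$) and the $u_i',v_i',\rho_i,\sigma_i$ ($i\ge1$) form a basis of the $2$-chains of $L$. Both this change of basis and its inverse express an element of index $i$ through elements of indices $i$ and $i-1$. The $c_i,\rho_i,\sigma_i$ form a basis of $H_2(L)$.*

*(b) The cycles $\rho_i$ and $\sigma_i$ are spherical in $L_{\{i-1,i\}}$, and $c_i$ is spherical in $L_{\{i,i+1\}}$.*

*(c) In the quotient of $\pi_1(L_{[j,\infty)})$ by the normal closure of $t$, we have $a_i=b_i=1$ for all $i>j$.*

*Proof. (a)* We first replace $u_i,v_i$ by $u_i',v_i'$, and then $r_i,s_i$ by $\rho_i,\sigma_i$, for all $i\ge1$. The inverse substitutions are $r_i=\rho_i+2u_i'$ and $s_i=\sigma_i+3v_i'$, together with $u_i=u_i'+2r_i-r_{i-1}$ and $v_i=v_i'-s_{i-1}$. The last assertion holds because the boundaries of the remaining basis elements are linearly independent.

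*(b)* The word $tu_it^{-1}$ bounds one copy of the cell $u_i$. On the other hand, five copies of $r_i$ and two of $r_{i-1}$ convert it into $a_i^{-5}a_{i-1}^2$. This word is conjugate to $u_i^{-1}$, so it bounds the cell $u_i$ with the opposite orientation. The two null-homotopies form a sphere whose class has coefficient $\pm2$ on $u_i$. Every cycle supported on $u_i,r_i,r_{i-1}$ is a multiple of $\rho_i$, so this class is $\pm\rho_i$.

The relation $s_i$ is a consequence of $v_i$ and $s_{i-1}$. This gives a sphere supported on these three cells that passes once over $s_i$. Its class must be $\pm\sigma_i$.

For $c_i$ we use Hopf's theorem: a class in $H_2$ of a connected complex is spherical if and only if its image in $H_2$ of the fundamental group is zero. For commuting elements $x,y$ of $\pi=\pi_1(L_{\{i,i+1\}})$, let $x\wedge y\in H_2(\pi)$ be the class of the corresponding torus. It is invariant under simultaneous conjugation, and $x^k\wedge y^l=kl(x\wedge y)$. The image of $c_j$ is $\tau_j=a_j\wedge b_j$ for $j=i,i+1$. Conjugation by $t$ gives $\tau_j=-4\tau_j$, so $5\tau_j=0$. Moreover,
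$$6\tau_i=a_i^2\wedge b_i^3=a_{i+1}^5\wedge b_{i+1}=5\tau_{i+1}=0.$$
Hence $\tau_i=0$.

*(c)* When $t=1$, the relators $r_i,s_i$ give $a_i^2=b_i^3=1$ for $i\ge j$. For $i>j$ it follows that $a_i=a_i^5=a_{i-1}^2=1$ and $b_i=b_{i-1}^3=1$. ∎

Part (c) is the tower condition: once the meridian is filled in, the loops of each tail contract in the preceding tail.

### 3.2. Handlebodies

Fix $n\ge5$. In this subsection we work in the smooth category and round all corners. Let
$$X_0=B^n\times[-1,\infty),\qquad D=B^{n-2}\times[-1,\infty),$$
where $B^{n-2}\subset B^n$ is the standard ball pair. Then $(\partial X_0,\partial D)\cong(\mathbb R^n,\mathbb R^{n-2})$. The complement $X_0\setminus D$ is homotopy equivalent to a meridian circle, which we call $t$. Loops are based along a ray $\{*\}\times[0,\infty)$ in $\partial X_0\setminus\partial D$.

We shall attach to $X_0$ locally finite families of handles of indices $1,2,3$, in this order and away from $D$. Any resulting $(n+1)$-manifold $X'$ has a locally finite spine $Y$, consisting of the ray $\{0\}\times[0,\infty)$ and one $k$-cell for each $k$-handle. It is the mapping cylinder of a proper map $\partial X'\to Y$, and $D$ is the subcylinder of $\partial D$.

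Since $2+3<n+1$, a map of a $2$-complex into $X'$ can be moved slightly off $Y$ and then slid along the lines of the cylinder into $\partial X'$. We call this *pushing to the boundary*. It fixes points that are already in the boundary. It keeps a map disjoint from $D$ if it was so initially, and it preserves local finiteness of a family of compact $2$-complexes. In particular,
$$\pi_1(\partial X')\cong\pi_1(X'),\qquad\pi_1(\partial X'\setminus\partial D)\cong\pi_1(X'\setminus D).\tag{2}$$

*Handles of indices 1 and 2.* For each $i\ge0$ attach two orientable $1$-handles $a_i,b_i$ to the side of the block $B^n\times[i,i+1]$. Represent the relators of $G$ by disjoint embedded circles in the new boundary, away from $\partial D$. The circles for $r_i,s_i,c_i$ are taken in the $i$th block with its $1$-handles. Those for $u_i,v_i$ are taken in the blocks $i-1$ and $i$ with their $1$-handles. Attach $2$-handles along these circles, with framings for which a spin structure extends. Call the result $X_2$.

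Then $X_2\setminus D\simeq L$. Under this equivalence, $L_I$ corresponds to the blocks indexed by $I$ together with the handles for the cells of $L_I$.

*Handles of index 3.* By Lemma 3.1(b), the classes $c_i$ ($i\ge0$) and $\rho_i,\sigma_i$ ($i\ge1$) are represented by a locally finite family of singular $2$-spheres in $X_2\setminus D$. Push them to the boundary. Since $n\ge5$, they can be made embedded and pairwise disjoint. Their normal bundles have rank $n-2\ge3$ and vanishing $w_2$, so they are trivial. Attach $3$-handles along these spheres, and call the result $X$.

*Four more handles.* Choose disjoint embedded circles in $\partial X_2\setminus\partial D$ that represent $a_0$ and $b_0$ and miss the spheres just used. Attach $2$-handles $u_0,v_0$ to $X_2$ along them, again extending the spin structure. The relations $r_0$ and $s_0$ follow from $a_0=1$ and $b_0=1$, respectively. So the cycles
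$$\rho_0=r_0-2u_0,\qquad\sigma_0=s_0-3v_0$$
are spherical in the complement of $D$. As before, represent them by embedded framed spheres in the boundary, disjoint from $\partial D$, from each other and from the earlier spheres. Attaching $3$-handles along all the spheres, old and new, gives a manifold $X^+$. It is the union of $X$ and four handles that miss $D$.

**Lemma 3.2.** *(a) $H_1(\partial X)\cong\mathbb Z/6$ is generated by $a_0$ and $b_0$, and $H_2(\partial X)=0$.*

*(b) $\partial X^+$ is contractible.*

*(c) $\partial X^+$ is simply connected at infinity. That is, each compact set $C$ lies in a compact set $C'$ such that loops outside $C'$ are null-homotopic outside $C$.*

*Proof. (a)* By Lemma 3.1(a), the handle chain complex of $(X,X_0)$ is the direct sum of the two complexes
$$r_0\mapsto2a_0,\qquad s_0\mapsto3b_0$$
and of infinitely many complexes $\mathbb Z\xrightarrow{1}\mathbb Z$. So the reduced homology of $X$ is $\mathbb Z/2\oplus\mathbb Z/3$ in degree $1$ and zero otherwise.

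Since $X_0$ is a half-space, $H^*_c(X_0)=0$. Thus $H^*_c(X)$ is computed by the finitely supported cochains on the handles. The change of basis in Lemma 3.1(a) and its inverse have only finitely many nonzero entries in each row and each column. Hence the same direct sum decomposition applies to these cochains, and $H^k_c(X)=0$ for $k\ne2$.

By duality, $H_k(X,\partial X)\cong H^{n+1-k}_c(X)$ vanishes for $k\ne n-1$, and in particular for $k\le3$. Therefore $H_k(\partial X)\to H_k(X)$ is an isomorphism for $k\le2$.

*(b)* For $X^+$ replace $r_0,s_0$ in the basis by $u_0,v_0,\rho_0,\sigma_0$. Now every summand has the form $\mathbb Z\xrightarrow{1}\mathbb Z$. The argument of (a) shows that $X^+$ is acyclic and that $H_*(X^+,\partial X^+)=0$. So $\partial X^+$ is acyclic.

In $\pi_1(X^+)$ we have $t=1$. Lemma 3.1(c) then kills $a_i$ and $b_i$ for $i>0$, and the handles $u_0,v_0$ kill $a_0$ and $b_0$. By (2), $\partial X^+$ is simply connected, and hence contractible.

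*(c)* Let $Y$ be the spine of $X^+$. Let $Y_j\subset Y$ consist of the ray $\{0\}\times[j,\infty)$, the $1$-cells $a_i,b_i$ with $i\ge j$, and the $2$-cells corresponding to those of $L_{[j,\infty)}$. Every compact set misses $Y_j$ for large $j$. By local finiteness, a loop sufficiently far out in $Y$ can be homotoped into the $1$-skeleton of $Y_{j+1}$ without meeting a given compact set. By Lemma 3.1(c), it then contracts in $Y_j$. So $Y$ is simply connected at infinity.

Let $q\colon X^+\to Y$ be the projection of the mapping cylinder, which is proper. Given a compact $C\subset\partial X^+$, any loop sufficiently far out in $\partial X^+$ bounds a singular disk in $q^{-1}(Y\setminus q(C))$. Pushing this disk to the boundary gives a null-homotopy in $\partial X^+\setminus C$. ∎

### 3.3. The wild sphere

*Proof of Theorem 2.3.* We use the following form of Stallings' theorem: a contractible open PL $n$-manifold, $n\ge5$, that is simply connected at infinity is PL homeomorphic to $\mathbb R^n$ ([St]; see [Si] for the condition at infinity as stated in Lemma 3.2(c)).

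Triangulate the smooth pair $(\partial X^+,\partial D)$. By Lemma 3.2(b) and (c), there is a PL homeomorphism $\partial X^+\cong S^n\setminus\infty$. Since $\partial D\cong\mathbb R^{n-2}$ is a closed subset of $\partial X^+$, the set $\Sigma=\partial D\cup\infty$ is an $(n-2)$-sphere. It satisfies (a).

The manifolds $\partial X$ and $\partial X^+$ differ by four surgeries away from $\partial D$. So they coincide outside compact subsets disjoint from $\partial D$. It follows that the one-point compactification $P=\partial X\cup\infty$ is a closed connected orientable manifold, and that $\Sigma$ has a common open neighborhood $O$ in $P$ and in $S^n$.

Removing a point from $P$ does not change $H_1$ or $H_2$, so Lemma 3.2(a) gives (b). Finally, by (2),
$$\pi_1(P\setminus\Sigma)=\pi_1(\partial X\setminus\partial D)\cong\pi_1(X\setminus D)\cong G.$$
The elements $t$, $a=a_0$ and $b=b_0$ satisfy (c). ∎

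This completes the proofs of Theorems 1.1 and 1.2.

*Remarks. (i)* One can see exactly where the proof of Theorem 2.2 fails for $P\setminus\Sigma$. The classes $\alpha$ and $\beta$ still exist, with $\alpha(a_i)=(2/5)^i$ and $\beta(b_i)=3^i$. These values are $2$-adic and $3$-adic integers, respectively, in agreement with Lemma 2.1(a). But $\alpha\smile\beta$ takes the value $(6/5)^i$ on the torus $c_i$. This sequence is $5$-adically unbounded, so no nonzero multiple of the product comes from a class with coefficients in $(\mathbb Z_5)_{-4}$.

*(ii)* Let $\Gamma$ be the group with generators $t,a,b$ and relations $(*)$. By Lemma 3.1, $H_2(G)=0$, and the natural map $\Gamma\to G$ is an isomorphism on $H_1$ and kills $[a,b]$. No finitely presented group can replace $G$ here. Indeed, finitely many $3$-cells would kill $H_2$ of its presentation complex, and Theorem 2.2 would apply with $A$ a circle. In the language of localizations, the example exploits a difference between Levine's algebraic closure [Le1] and Bousfield's $H\mathbb Z$-localization [Bo].

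*(iii)* The duality argument in §2.3 needs $M$ to be closed. It does not decide whether every embedding of an $(n-2)$-*cell* in $\mathbb R^n$, $n\ge5$, has PL approximations. The restriction $n\ge5$ is used throughout §3.2, and we do not know whether there is a stably wild $2$-sphere in $S^4$. The spheres of [HP] are locally flat, so they are not stably wild.
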